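# Homogenization and perturbation of parabolic measure in rough domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the parabolic measure of real, measurable, not necessarily symmetric divergence-form operators in open subsets of space-time. Our only standing assumption is that the complement is thick in the past of each boundary point. No connectivity, rectifiability or graph structure is required. For coefficients that are periodic in the spatial variables, with arbitrary dependence on time, we prove that parabolic measure agrees with that of an effective operator down to the scale of the period, uniformly in the pole. If the boundary is Ahlfors regular, then for each $1<p<\infty$ the two operators satisfy large-scale $L^p$ Dirichlet estimates in exactly the same domains. For space-time periodic coefficients we homogenize the Dirichlet problem with oscillating data whenever the boundary has an irrational normal almost everywhere. At small scales, an entropy inequality extends the Fefferman–Kenig–Pipher perturbation theorem to domains without any connectivity.

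## 1. Introduction and statement of the main results

By Dahlberg's theorem [D1], the $L^2$ Dirichlet problem for the Laplacian is solvable in Lipschitz domains. Fabes and Salsa [FS] proved the caloric version in Lipschitz cylinders, and Lewis and Murray [LM] obtained $L^p$ solvability, for some $p$, above regular Lip(1,1/2) graphs. Conversely, under mild background hypotheses, solvability for the heat equation forces the boundary to be parabolic uniformly rectifiable [BHMN]. For general measurable coefficients absolute continuity fails even in smooth domains [CFK]. Two hypotheses that can restore it concern us here: periodicity, and closeness to a good operator near the boundary.

The periodic theory begins with Avellaneda and Lin [AL] in smooth domains, and with Dahlberg and with Kenig and Shen [KS] in Lipschitz domains. Shen and Zhuge [SZ] recently proved large-scale estimates for measurable elliptic coefficients in Lipschitz domains, and [DGQM] treats coefficients that are periodic on Whitney boxes. Parabolic operators with time-independent coefficients are covered by [LN]. For time-dependent, spatially periodic coefficients, Nyström [N2] proved global reverse Hölder estimates in the half-space, and above Lipschitz graphs that are compatible with the period lattice. His proof compares the Green function with a corrected height function. He has since shown that the global $L^2$ estimate can fail without tangential periodicity [N3]. All these arguments need a boundary with a transverse direction.

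The perturbation theory is due to Dahlberg [D2], R. Fefferman [F], and Fefferman, Kenig and Pipher [FKP]. Its parabolic version in Lip(1,1/2) cylinders is in [N1]. The elliptic theory has been extended to uniform domains with thick complement [AHMT, CDMT], where the measure is still doubling. Without connectivity, Carleson measure estimates are known to be stable [CHM]. To our knowledge, the stability of $L^p$ solvability under large Carleson perturbations has remained open in that generality, even for elliptic operators.

In this paper we remove the geometric structure from both theories. The main result compares the parabolic measure of a periodic operator with that of its effective operator, set by set, in an arbitrary thick domain. It follows that periodic oscillation has no effect at all on large-scale $L^p$ solvability.

We also obtain the homogenization of oscillating Dirichlet data. That problem has been studied in smooth domains by Gérard-Varet and Masmoudi [GM], in [AKMP], and, for non-divergence equations, by Feldman [Fe]. We know of no earlier result for general Lipschitz boundaries and measurable coefficients.

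### 1.1. The coefficients and the parabolic geometry

Let $d\ge2$. We write $Z=(X,t)\in\mathbb R^d\times\mathbb R$ and $\|Z\|=\max(|X|,|t|^{1/2})$. Distances and balls $B(Z,r)$ refer to this metric, and $B^-(Z,r)$ is the part of $B(Z,r)$ before time $t$. We consider
$$\mathcal H=\partial_t-\operatorname{div}(A\nabla),\qquad \mu|\xi|^2\le A\xi\cdot\xi,\quad |A\xi|\le\Lambda|\xi|,\tag{1.1}$$
where $A=A(X,t)$ is real and measurable on $\mathbb R^{d+1}$, and $\nabla$, $\operatorname{div}$ act on $X$.

Let $\Omega$ be open, with boundary $\Sigma\ne\emptyset$. Set $\delta(Z)=\operatorname{dist}(Z,\Sigma)$ and $\Delta(Z,r)=\Sigma\cap B(Z,r)$. For $E\subset\Sigma$ and $z\in\Sigma$, put
$$E^R=\{y\in\Sigma:\operatorname{dist}(y,E)<R\},\qquad \mathcal C_\kappa(z)=\{Z\in\Omega:\|Z-z\|<\kappa\delta(Z)\}.$$

**Definition 1.1.** We call $\Omega$ *thick* if there are $M,\beta>0$ such that, for all $z\in\Sigma$ and $r>0$, the set $\overline{B^-(z,r)}\setminus\Omega$ supports a probability measure $\nu$ with $\nu(B(W,\rho))\le M(\rho/r)^{d+\beta}$ for all $W,\rho$.

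We call $\Sigma$ *Ahlfors regular* if its $(d+1)$-dimensional parabolic Hausdorff measure $\sigma$ satisfies
$$M^{-1}r^{d+1}\le\sigma(B^-(z,r))\le\sigma(B(z,r))\le Mr^{d+1},\qquad z\in\Sigma,\ r>0.$$

The second condition is the time-backward regularity of [GH], and it implies the first. Lip(1,1/2) graphs are Ahlfors regular. The cylinder over any simply connected proper subdomain of the plane is thick.

### 1.2. Parabolic measure and the Dirichlet problem

For thick $\Omega$, let $\omega^P$ be the parabolic measure of $\mathcal H$ with pole $P\in\Omega$, and let $u_f(P)=\int f\,d\omega^P$. Put $Nu(z)=\sup_{\mathcal C_2(z)}|u|$, with $\sup\emptyset=0$.

Suppose that $\Sigma$ is Ahlfors regular and $1<p<\infty$. Norms are taken with respect to $\sigma$, and $f$ ranges over $C_c(\Sigma)$. We say that:

- $(D_p)$ holds if $\|Nu_f\|_p\le C\|f\|_p$;
- $(D_p)$ holds *at large scales* if $\|Nu_f\|_p\le C\|f^\sharp\|_p$, where $f^\sharp(z)=\sup_{\Delta(z,1)}|f|$;
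- $(D_p)$ holds *locally* if, for each $R$, one has $\|N(u_f\mathbf 1_{B(z,R)})\|_p\le C_R\|f\|_p$ whenever $z\in\Sigma$ and $f$ is supported in $\Delta(z,1)$.

### 1.3. The effective operator

Assume that
$$A(X+k,t)=A(X,t),\qquad k\in\mathbb Z^d.\tag{1.2}$$
We use [N2, Lemma 4.1], with time reversed, in each coordinate direction. It gives unique bounded solutions $\chi_j$ on $\mathbb T^d\times\mathbb R$, with zero spatial mean, of
$$\partial_t\chi_j=\operatorname{div}\big(A(e_j+\nabla\chi_j)\big),$$
and these satisfy
$$\|\chi_j\|_\infty+\sup_a\|\nabla\chi_j\|_{L^2(\mathbb T^d\times(a,a+1))}\le C(d,\mu,\Lambda).\tag{1.3}$$
For an integer $T=T(d,\mu,\Lambda)$, fixed in Section 3, define
$$\hat A(t)e_j=\int_{\mathbb T^d}A(e_j+\nabla\chi_j)\,dX,\qquad \bar A(t)=\frac1T\int_{t-T}^t\hat A(s)\,ds.$$
The effective operator is $\bar{\mathcal H}=\partial_t-\operatorname{div}(\bar A(t)\nabla)$, and $\bar\omega^P$ is its parabolic measure.

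If $A$ is also one-periodic in $t$, then $\bar A$ is the usual constant homogenized matrix. In that case we write $Z^\varepsilon=(X/\varepsilon,t/\varepsilon^2)$, and $\mathcal H_\varepsilon$ is the operator with coefficients $A(Z^\varepsilon)$.

### 1.4. Statement of the main results

**Theorem 1.2.** *Assume (1.1) and (1.2), and let $\Omega$ be thick. There are $C,\gamma>0$, depending only on $d,\mu,\Lambda,M,\beta$, such that*
$$\omega^P(E)\le\bar\omega^P(E^R)+CR^{-\gamma},\qquad \bar\omega^P(E)\le\omega^P(E^R)+CR^{-\gamma}$$
*for every $P\in\Omega$, every Borel set $E\subset\Sigma$ and every $R\ge1$.*

The error does not depend on $\delta(P)$. However far away the pole is, the two exit distributions differ essentially by a displacement of boundedly many periods. Some displacement must be allowed, since $A$ is only measurable and the measures need not be mutually absolutely continuous.

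**Theorem 1.3.** *Assume (1.1) and (1.2). Let $\Sigma$ be Ahlfors regular and let $1<p<\infty$.*

(i) *$(D_p)$ holds at large scales for $\mathcal H$ if and only if it holds at large scales for $\bar{\mathcal H}$.*

(ii) *$(D_p)$ holds for $\mathcal H$ if and only if it holds locally for $\mathcal H$ and at large scales for $\bar{\mathcal H}$.*

*The constants in each conclusion depend only on $d,\mu,\Lambda,M,p$ and on those in the hypotheses.*

**Corollary 1.4.** *In Theorem 1.3, suppose that $A$ is also one-periodic in $t$. Then the solutions for $\mathcal H_\varepsilon$ satisfy*
$$\|Nu_f\|_p\le C\,\Big\|\sup_{\Delta(\cdot,\varepsilon)}|f|\Big\|_p$$
*uniformly in $\varepsilon>0$ if and only if $(D_p)$ holds for the constant-coefficient operator $\bar{\mathcal H}$.*

A unit vector $\nu\in\mathbb R^d$ is the *inner normal* at $z=(X_z,t_z)\in\Sigma$ if, for each $\eta>0$, the following holds for all $Z$ sufficiently close to $z$:

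- $Z\in\Omega$ when $(X-X_z)\cdot\nu>\eta\|Z-z\|$;
- $Z\notin\Omega$ when $(X-X_z)\cdot\nu<-\eta\|Z-z\|$.

We call $\nu$ *irrational* if it is not a multiple of an integer vector.

**Theorem 1.5.** *Let $A$ satisfy (1.1) and be $\mathbb Z^{d+1}$-periodic. For each irrational $\nu$ there is a probability measure $m_\nu$ on $\mathbb T^{d+1}$, depending only on $A$ and $\nu$, with the following property.*

*Let $\Omega$ be thick, and suppose that it has an irrational inner normal $\nu(z)$ at $\bar\omega^P$-almost every $z$. Let $g$ be bounded and uniformly continuous on $\Sigma\times\mathbb T^{d+1}$. Let $u_\varepsilon$ be the bounded solution of $\mathcal H_\varepsilon u_\varepsilon=0$ with boundary values $g(z,z^\varepsilon)$. Then*
$$\lim_{\varepsilon\to0}u_\varepsilon(P)=\int_\Sigma\bar g\,d\bar\omega^P,\qquad \bar g(z)=\int_{\mathbb T^{d+1}}g(z,\cdot)\,dm_{\nu(z)}.$$

By Rademacher's theorem and [FS], this applies to every Lipschitz cylinder whose normal is irrational almost everywhere.

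The last theorem uses no periodicity. Let $A_0,A_1$ satisfy (1.1), with operators $\mathcal H_0,\mathcal H_1$ and measures $\omega_0,\omega_1$. Set
$$a(Z)=\operatorname*{ess\,sup}_{B(Z,\delta(Z)/2)}|A_1-A_0|,\qquad \mathcal A_\kappa(z)^2=\iint_{\mathcal C_\kappa(z)\cap\{\delta<1\}}\frac{a^2}{\delta^{d+2}}.$$

**Theorem 1.6.**

(i) *Let $\Omega$ be thick. There is $\kappa=\kappa(d,\mu,\Lambda,M,\beta)$ such that, for every $P$, the measures $\omega_0^P$ and $\omega_1^P$ are mutually absolutely continuous on $\{\mathcal A_\kappa<\infty\}$.*

(ii) *Let $\Sigma$ be Ahlfors regular, and suppose that*
$$\sup_{z\in\Sigma,\ r>0}r^{-d-1}\iint_{B(z,r)\cap\Omega}\frac{a^2}{\delta}<\infty.\tag{1.4}$$
*If $(D_p)$ holds for $\mathcal H_0$ for some $p<\infty$, then $(D_q)$ holds for $\mathcal H_1$ for some $q<\infty$.*

### 1.5. Discussion of the proofs

Boundary comparison and doubling are not available here. We replace them by one property of the underlying diffusion: in a thick domain it spends an expected time $O(r^2)$ at distance about $r$ from the boundary.

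*The large-scale estimates.* We evaluate a solution of one equation along the diffusion of the other, moving from Whitney ball to Whitney ball, as in Muller's walk on spheres [Mu]. A step at height $r$ produces an interior homogenization error $r^{-\gamma}$. The expected number of steps at each dyadic height is bounded. The errors above height $R$ therefore sum to $O(R^{-\gamma})$, whatever the shape of $\Sigma$.

*The small-scale estimate.* We test the equation for the logarithm of a positive $\mathcal H_1$-solution against the Green function of $\mathcal H_0$. This bounds the relative entropy of the two measures by a weighted Fisher information. Bogachev, Röckner and Shaposhnikov [BRS] proved a bound of the same kind for transition densities in the whole space.

### 1.6. Organization of the paper

Section 2 collects the potential theory. Theorems 1.2, 1.3, 1.5 and 1.6 are proved in Sections 3, 4, 5 and 6, respectively. Section 7 discusses graph domains and the scope of the results.

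## 2. Technical tools

**Convention on constants.** Constants $c,C$ depend only on $d,\mu,\Lambda,M,\beta$ and on the quantitative hypotheses of the statement being proved. When two operators occur, we use common ellipticity bounds.

### 2.1. The diffusion

We use the standard theory of (1.1): Caccioppoli's inequality, local boundedness, Harnack's inequality, and Hölder continuity in the interior and up to the parabolic boundary of a cylinder [LSU]. We also use Aronson's two-sided Gaussian bounds for the fundamental solution $\Gamma$ [Ar].

The function $\Gamma$ is the transition density of a continuous strong Markov process $Z_s=(X_s,t-s)$, $s\ge0$, which moves backward in time; see [St, Le]. We write $\mathbb P_Z$ and $\mathbb E_Z$ when it starts at $Z$. It has the following properties.

- If $u$ is a solution in an open set $D$, then $u(Z_s)$ is a local martingale until the exit from $D$.
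- The law of the process up to that exit depends only on $A|_D$.
- The mean exit time from $B(Z,r)$, starting at $Z$, is at least $cr^2$.

If $\zeta$ is the exit time from $\Omega$, then $\omega^P$ is the law of $Z_\zeta$ under $\mathbb P_P$.

Let $m$ be a bounded probability density with compact support in $\Omega$, and put $\omega^m=\iint\omega^Zm(Z)\,dZ$. The Green potential $G$ of $m$ is defined by
$$\iint Gg=\mathbb E_m\int_0^\zeta g(Z_s)\,ds.$$
It is a nonnegative, locally bounded weak solution of $-\partial_tG-\operatorname{div}(A^{\mathsf T}\nabla G)=m$ in $\Omega$.

### 2.2. Boundary decay and occupation times

In this subsection $\Omega$ is thick. The first lemma is the familiar Bourgain-type estimate; compare [GH].

**Lemma 2.1.** *There are $K\ge2$ and $c,\alpha>0$ such that, for $Z\in\Omega$ and $r>0$,*
$$\mathbb P_Z\big(Z_s\in B(Z,K\delta(Z))\text{ for all }s\le\zeta\big)\ge c,\tag{2.1}$$
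$$\mathbb P_Z\big(Z_s\notin B(Z,r)\text{ for some }s\le\zeta\big)\le C(\delta(Z)/r)^\alpha.\tag{2.2}$$

*Proof.* Rescale so that $\delta(Z)=1$, and let $z\in\Sigma$ be a nearest point. Take $\nu$ from Definition 1.1 for $z$ and a radius $L$. The part of $\operatorname{supp}\nu$ after time $t_z-4$ is covered by $CL^d$ balls of radius $3$. Its mass is thus at most $CL^{-\beta}$, and we fix $L$ so that this is at most $1/2$.

The potential $U=\int\Gamma(\cdot\,;W)\,d\nu(W)$ is a solution in $\Omega$. The lower Gaussian bound gives $U(Z)\ge c$. The bound $\Gamma(W';W)\le C\|W'-W\|^{-d}$ and the growth condition on $\nu$ give $U\le C$ everywhere. For large $K$ they also give $U\le CK^{-d}$ outside $B(Z,K/2)$. Optional stopping now yields (2.1) if $K$ is large.

For (2.2), apply (2.1) at the successive exit times from the balls $B(z,(2K+2)^j)$. ∎

In particular $\zeta<\infty$ almost surely. If $f$ is bounded and continuous, then $u_f$ is the unique bounded solution that is continuous up to $\Sigma$ and equals $f$ there.

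For $j\in\mathbb Z$ and $g\ge0$ on $\Omega$, put
$$\Omega_j=\{2^j\le\delta<2^{j+1}\},\qquad g_j^*(z)=\sup\{g(Z):Z\in\Omega_j\cap\mathcal C_K(z)\}.$$

**Lemma 2.2.** *For Borel $g\ge0$ and $P\in\Omega$,*
$$\mathbb E_P\int_0^\zeta(g\mathbf 1_{\Omega_j})(Z_s)\,ds\le C4^j\int g_j^*\,d\omega^P,\tag{2.3}$$
$$\mathbb E_P\int_0^\zeta\mathbf 1_{\Omega_j}(Z_s)\,ds\le C4^j\min\big(1,2^{-j}\delta(P)\big)^\alpha.\tag{2.4}$$

*Proof.* Suppose that $s<\zeta$ and $Z_s\in\Omega_j$. By (2.1), with conditional probability at least $c$ the process stays in $B(Z_s,K\delta(Z_s))$ until time $\zeta$. On that event $g(Z_s)\le g_j^*(Z_\zeta)$ and $\zeta-s\le4^{j+1}K^2$. Hence
$$\mathbb E_P\big[\mathbf 1_{\{s<\zeta\}}(g\mathbf 1_{\Omega_j})(Z_s)\big]\le c^{-1}\,\mathbb E_P\big[g_j^*(Z_\zeta)\mathbf 1_{\{0<\zeta-s\le4^{j+1}K^2\}}\big].$$
Integration in $s$ gives (2.3).

For (2.4), restart the process when $\delta$ first reaches $2^j$. Apply (2.3) with $g=1$, and bound the probability of reaching that height by (2.2). ∎

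### 2.3. Maximal function estimates

In this subsection $\Sigma$ is Ahlfors regular. We have $|u(W)|\le Nu$ on $\Delta(W,2\delta(W))$, and therefore
$$|u(W)|\le C\delta(W)^{-d-1}\int_{\Delta(W,2\delta(W))}Nu\,d\sigma.\tag{2.5}$$
By monotone convergence, the large-scale estimate extends to nonnegative lower semicontinuous data. The estimate $(D_p)$ extends to Borel data in $L^p$.

**Lemma 2.3.** *Let $L\ge\delta(Z)$, and let $f\ge0$ be a bounded Borel function that vanishes on $\Delta(Z,L)$. Then*
$$u_f(Z)\le C\Big(\frac{\delta(Z)}L\Big)^\alpha L^{-d-1}\int_{\Delta(Z,5L)}N(u_f\mathbf 1_{B(Z,L)})\,d\sigma.$$

*Proof.* By (2.2), $u_f(Z)\le C(\delta(Z)/L)^\alpha\sup_{\Omega\cap\overline{B(Z,L/2)}}u_f$. Also by (2.2), $u_f$ vanishes continuously on $\Delta(Z,L)$. Its extension by zero is therefore a subsolution in $B(Z,L)$, and the supremum is at most $CL^{-d-2}\iint_{\Omega\cap B(Z,L)}u_f$.

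Now apply (2.5) to $u_f\mathbf 1_{B(Z,L)}$. Fubini's theorem and the bound $\iint_{\mathcal C_2(z)\cap\{\delta<2L\}}\delta^{-d-1}\le CL$ finish the proof. ∎

The next criterion is due to Bennewitz and Lewis [BL] and, in the parabolic case, to Genschaw and Hofmann [GH]. We include a short proof. Below, $\mathcal M$ is the Hardy–Littlewood maximal operator on $\Sigma$.

**Lemma 2.4.** *Suppose that there are $K_1\ge2$ and $\epsilon_0,c_0\in(0,1)$ such that, for all $Z\in\Omega$ and all Borel $E\subset\Sigma$,*
$$\sigma\big(E\cap B(Z,K_1\delta(Z))\big)\le\epsilon_0\delta(Z)^{d+1}\ \Longrightarrow\ \omega^Z(E)\le1-c_0.$$
*Then $(D_q)$ holds for some $q<\infty$.*

*Proof.* We may decrease $\epsilon_0$. Let $E$ be relatively open, with $\sigma(E)<\epsilon_0\delta(P)^{d+1}$. Choose a continuous $\phi$ with $\mathbf 1_{[0,K_1]}\le\phi\le\mathbf 1_{[0,2K_1)}$, and set
$$\rho(Z)=\delta(Z)^{-d-1}\int_E\phi\big(\|z-Z\|/\delta(Z)\big)\,d\sigma(z).$$
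This function is continuous, and $\rho(P)<\epsilon_0$. If $\epsilon_0$ is small, then $\rho>\epsilon_0$ near every point of $E$. Hence a path from $P$ that ends in $E$ first meets the set $\{\rho=\epsilon_0\}$.

At a point $W$ of that set, $\omega^W(E)\le1-c_0$. By (2.2), choose $K_2$ with $\omega^W(\Delta(W,K_2\delta(W)))\ge1-c_0/2$. This surface ball lies in the open set $E'=\{\mathcal M\mathbf 1_E>\epsilon_1\}$, for a fixed $\epsilon_1>0$. Thus
$$\omega^P(E)\le\frac{1-c_0}{1-c_0/2}\,\omega^P(E'),\qquad\sigma(E')\le C\sigma(E).$$
Iteration and outer regularity give $\vartheta>0$ such that $\omega^P(E)\le C(\sigma(E)/\delta(P)^{d+1})^\vartheta$ for all $P$ and all Borel $E$.

Now let $E\subset\Sigma\setminus B(Z,L)$, with $L\ge\delta(Z)$. For $W\in\Omega\cap\overline{B(Z,L/2)}$ we also have $\omega^W(E)\le C(\delta(W)/L)^\alpha$. The smaller of the two bounds is at most $C(\sigma(E)/L^{d+1})^{\vartheta'}$, for some $\vartheta'\in(0,1)$. By (2.2),
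$$\omega^Z(E)\le C(\delta(Z)/L)^\alpha\big(\sigma(E)/L^{d+1}\big)^{\vartheta'}.$$
Apply this to the level sets of $f$ in dyadic annuli around $Z$. For $q_0>1/\vartheta'$ we obtain $Nu_f\le C(\mathcal M|f|^{q_0})^{1/q_0}$. Hence $(D_q)$ holds for $q>q_0$. ∎

## 3. Homogenization down to the period

We assume (1.2), and first check that $\bar A$ is elliptic. Let $\chi=\sum\xi_j\chi_j$. Testing the corrector equation with $\chi$ gives
$$\hat A\xi\cdot\xi=\int_{\mathbb T^d}A(\xi+\nabla\chi)\cdot(\xi+\nabla\chi)+\frac12\frac{d}{dt}\int_{\mathbb T^d}\chi^2.$$
By (1.3), $\bar A\xi\cdot\xi\ge(\mu-C/T)|\xi|^2$ and $|\bar A|\le C$. We fix $T$ so that $C/T\le\mu/2$.

### 3.1. The interior estimate

The following is a standard two-scale expansion, as in [GS], with one extra term for the non-periodic dependence on time.

**Lemma 3.1.** *There are $C,\gamma_0>0$ with the following property. Let $\phi$ be a bounded solution, in $B(Z,2r)$, of one of the equations $\mathcal H\phi=0$ and $\bar{\mathcal H}\phi=0$. Let $u$ and $v$ solve $\mathcal Hu=0$ and $\bar{\mathcal H}v=0$ in $B(Z,r)$, both with the values $\phi$ on the parabolic boundary. Then*
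$$|u(Z)-v(Z)|\le Cr^{-\gamma_0}\sup|\phi|.$$

*Proof.* We may assume that $\sup|\phi|=1$, that $Z=0$, and that $r$ is large. The function $\phi$ is Hölder continuous on $\overline{B(0,r)}$ with scale-invariant bounds. So are $u$ and $v$, say with exponent $\beta_1$.

Put $\ell=r^{3/4}$ and $B'=\{|X|<r-\ell,\ \ell^2-r^2<t<r^2\}$. On the parabolic boundary of $B'$ we have $|u-v|\le C(\ell/r)^{\beta_1}$. Since $\bar A$ does not depend on $X$, the spatial derivatives of $v$ are solutions. Hence, in $B'$,
$$|\nabla^kv|\le C_k\ell^{-k},\qquad|\partial_t\nabla^kv|\le C_k\ell^{-k-2}.$$

Let $q_{ij}=(A(e_j+\nabla\chi_j))_i$. The function $q_{ij}-\hat A_{ij}$ has zero spatial mean, so it equals $\operatorname{div}\psi_{ij}$ with $\psi_{ij}$ periodic in $X$. By (1.3), we can take $\psi_{ij}$ uniformly bounded in $L^2$ on unit cells. The matrix
$$b(t)=\int_{t-T}^t\Big(1-\frac{t-s}T\Big)\hat A(s)\,ds$$
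is bounded, and $b'=\hat A-\bar A$.

Summing over repeated indices, set $V=v+\chi_j\partial_jv+b_{ij}\partial_{ij}v$. The corrector equation gives $\mathcal HV=\operatorname{div}F+f$, where
$$F=-\psi_{ij}\partial_{ij}v-\chi_jA\nabla\partial_jv-b_{ij}A\nabla\partial_{ij}v,$$
$$f=\psi_{ij}\cdot\nabla\partial_{ij}v+\chi_j\partial_t\partial_jv+b_{ij}\partial_t\partial_{ij}v.$$
The root mean squares of $F$ and $f$ over $B'$ are at most $C\ell^{-2}$ and $C\ell^{-3}$, respectively.

Let $u'$ solve $\mathcal Hu'=0$ in $B'$ with boundary values $V$. By the energy and Poincaré inequalities, the root mean square of $V-u'$ is at most $C(r\ell^{-2}+r^2\ell^{-3})\le Cr^{-1/4}$. Moreover $|V-v|\le C/\ell$, and the maximum principle gives $|u'-u|\le C(\ell/r)^{\beta_1}+C/\ell$.

Thus the root mean square of $u-v$ over $B'$ is at most $Cr^{-\beta_1/4}$. Averaging over $B(0,\theta r)$ and using Hölder continuity, we get
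$$|u(0)-v(0)|\le C\theta^{\beta_1}+C\theta^{-(d+2)/2}r^{-\beta_1/4}.$$
Take $\theta$ to be a small negative power of $r$. ∎

### 3.2. Summation along the diffusion

In the rest of this section and in Section 4, $(\mathcal H_0,\mathcal H_1)$ denotes either ordering of the pair $\mathcal H,\bar{\mathcal H}$. The process $Z_s$ is that of $\mathcal H_0$.

**Proposition 3.2.** *Let $\Omega$ be thick, let $u$ be a bounded $\mathcal H_1$-solution in $\Omega$, and let $\rho\ge2$. Let $h$ be a nonnegative Borel function on $\Sigma$ such that $|u(W)|\le h(z)$ whenever $W\in\mathcal C_{4K}(z)$ and $\delta(W)\ge1$. Then there is a stopping time $\tau<\zeta$, with $\delta(Z_\tau)\le\rho$, such that*
$$|u(P)-\mathbb E_Pu(Z_\tau)|\le C\rho^{-\gamma_0}\int h\,d\omega_0^P.$$

*Proof.* Put $\tau_0=0$, $W_k=Z_{\tau_k}$ and $\delta_k=\delta(W_k)$. Let $\tau_{k+1}$ be the first exit time, after $\tau_k$, from $B(W_k,\delta_k/4)$. Let $k^*$ be the first index with $\delta_k\le\rho$, and set $\tau=\tau_{k^*}$. The index $k^*$ is finite, because the path is continuous and $\zeta<\infty$.

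Let $\mathcal F_s$ be the filtration of the process. For $k<k^*$, Lemma 3.1 gives
$$\big|u(W_k)-\mathbb E[u(W_{k+1})\mid\mathcal F_{\tau_k}]\big|\le C\delta_k^{-\gamma_0}\sup_{B(W_k,\delta_k/2)}|u|.\tag{3.1}$$
Define
$$g(Z)=\sup\big\{|u(W)|:\ \delta(W)\ge1,\ \|W-Z\|<\tfrac32\delta(W),\ \delta(Z)<\tfrac52\delta(W)\big\}.$$
If $Z\in\mathcal C_K(z)$, every such $W$ lies in $\mathcal C_{4K}(z)$. Hence $g_j^*\le h$ for all $j$.

For $\tau_k\le s<\tau_{k+1}$, the supremum in (3.1) is at most $g(Z_s)$, and $\frac34\delta_k<\delta(Z_s)<\frac54\delta_k$. The conditional mean of $\tau_{k+1}-\tau_k$ is at least $c\delta_k^2$. Summing (3.1) over $k<k^*$ and using (2.3), we obtain
$$|u(P)-\mathbb E_Pu(Z_\tau)|\le C\,\mathbb E_P\int_0^\zeta\big(g\,\delta^{-2-\gamma_0}\mathbf 1_{\{\delta>\rho/2\}}\big)(Z_s)\,ds\le C\sum_{2^j>\rho/4}2^{-j\gamma_0}\int h\,d\omega_0^P.$$
The series is geometric, and the proposition follows.### 3.3. Proof of Theorem 1.2

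We may assume $R\ge4$. Apply Proposition 3.2 with $u(Z)=\omega_1^Z(E)$, $h=1$ and $\rho=R^{1/2}$. Let $W=Z_\tau$.

If $\operatorname{dist}(W,E)\ge R/2$, then $u(W)\le CR^{-\alpha/2}$ by (2.2). Otherwise $\Delta(W,R/2)\subset E^R$, and (2.2) gives $\omega_0^W(E^R)\ge1-CR^{-\alpha/2}$. In both cases
$$u(W)\le\omega_0^W(E^R)+CR^{-\alpha/2}.$$
Taking expectations and using the strong Markov property, we find
$$\omega_1^P(E)\le\omega_0^P(E^R)+CR^{-\alpha/2}+CR^{-\gamma_0/2}.$$
The two orderings of the pair give the two inequalities. ∎

## 4. Proof of the large-scale reduction

*Proof of Theorem 1.3(i).* Assume that $(D_p)$ holds at large scales for $\mathcal H_0$. For Borel $h\ge0$ on $\Sigma$, define
$$h^\flat(z)=\sup_{r\ge1}r^{-d-1}\int_{\Delta(z,r)}h\,d\sigma,\qquad \mathcal Th=N\Big(Z\mapsto\int h^\flat\,d\omega_0^Z\Big).$$
The function $h^\flat$ is lower semicontinuous, and $(h^\flat)^\sharp\le Ch^\flat\le C\mathcal Mh$. Hence $\mathcal T$ is bounded on $L^p$, and it is bounded in the supremum norm. It is also monotone and sublinear.

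Let $0\le f\in C_c(\Sigma)$, let $u$ be the $\mathcal H_1$-solution with data $f$, and put $h=Nu$. By (2.5), $Ch^\flat$ is an admissible majorant in Proposition 3.2. So, for every $P$ and every $\rho\ge2$,
$$u(P)\le\mathbb E_Pu(Z_\tau)+C\rho^{-\gamma_0}\int h^\flat\,d\omega_0^P.\tag{4.1}$$

Let $W=Z_\tau$ and $z\in\Delta(W,K\delta(W))$. Split $f$ into its parts inside and outside $B(W,\rho^2)$. The first part is bounded by the constant $C_\rho(f^\sharp)^\flat(z)$, because $f(y)\le f^\sharp$ on $\Delta(y,1)$. By Lemma 2.3, the second part contributes at most $C\rho^{-\alpha}h^\flat(z)$ to $u(W)$.

Integrating in $z$ and using (2.1) for $\mathcal H_0$, we get
$$u(W)\le\int\big(C_\rho(f^\sharp)^\flat+C\rho^{-\alpha}h^\flat\big)\,d\omega_0^W.$$
Insert this in (4.1), use the strong Markov property, and take the supremum over $P$ in a cone. The result is the pointwise inequality
$$h\le C_\rho\mathcal Tf^\sharp+\epsilon\,\mathcal Th,\qquad \epsilon=C(\rho^{-\alpha}+\rho^{-\gamma_0}).$$

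Fix $\rho$ so that $\epsilon\mathcal T$ has norm at most $1/2$, both on $L^p$ and in the supremum norm. Since $h$ is bounded, iteration gives
$$h\le C_\rho\sum_{k\ge0}\epsilon^k\mathcal T^{k+1}f^\sharp.$$
Thus $\|Nu\|_p\le C\|f^\sharp\|_p$. For signed data use $|u_f|\le u_{|f|}$. ∎

*Proof of Theorem 1.3(ii).* Since $|f|\le f^\sharp$, the estimate $(D_p)$ implies its local and its large-scale version. By (i), it remains to show that these two versions for $\mathcal H$ together imply $(D_p)$.

Let $0\le f\in C_c(\Sigma)$. By a partition of unity, write $f=\sum f_i$, where $f_i\ge0$ is supported in $\Delta(z_i,1)$ and the points $z_i$ are $1/2$-separated. Put $u_i=u_{f_i}$ and $a_i=\sup_{\Omega\cap\partial B(z_i,3)}u_i$.

At a point $W\in\Omega\cap\partial B(z_i,3)$, apply Lemma 2.3 with $L=\max(2,\delta(W))$. The local estimate then gives $a_i\le C\|f_i\|_p$. By (2.1) and the strong Markov property,
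$$u_i(Z)\le Ca_i\,\omega^Z(\Delta(z_i,3K+3)),\qquad Z\in\Omega\setminus B(z_i,3).$$
Hence
$$u_f\le\sum_iu_i\mathbf 1_{B(z_i,3)}+Cu_g,\qquad g=\sum_ia_i\mathbf 1_{\Delta(z_i,3K+3)}.$$

The functions $N(u_i\mathbf 1_{B(z_i,3)})$ are supported in the balls $B(z_i,9)$, which have bounded overlap. So the local estimate controls the first sum. The large-scale estimate controls $u_g$, because $\|g^\sharp\|_p^p\le C\sum a_i^p\le C\|f\|_p^p$. ∎

*Proof of Corollary 1.4.* Parabolic dilations preserve $M$ and $\bar{\mathcal H}$. By Theorem 1.3(i), the stated estimate holds for $\mathcal H_\varepsilon$ uniformly in $\varepsilon$ if and only if it holds for $\bar{\mathcal H}$ uniformly in $\varepsilon$. For $f\in C_c(\Sigma)$, the function $\sup_{\Delta(\cdot,\varepsilon)}|f|$ dominates $|f|$ and tends to it in $L^p$. So the latter property is equivalent to $(D_p)$ for $\bar{\mathcal H}$. ∎

## 5. Oscillating boundary data

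In this section $A$ is $\mathbb Z^{d+1}$-periodic. We begin in a half-space, with an almost-periodicity argument of the kind used in [Fe].

**Lemma 5.1.** *Let $\nu$ be irrational. For $\phi\in C(\mathbb T^{d+1})$ and $s\in\mathbb R$, let $V_s$ be the bounded solution of $\mathcal HV_s=0$ in $\{X\cdot\nu>s\}$ with boundary values $\phi$. There is a probability measure $m_\nu$ on $\mathbb T^{d+1}$, independent of $\phi$, such that*
$$\lim_{L\to\infty}\ \sup_s\ \sup_{X\cdot\nu\ge s+L}\Big|V_s(Z)-\int\phi\,dm_\nu\Big|=0.$$

*Proof.* By (2.2), the uniform continuity of $\phi$, and the maximum principle, there is a modulus of continuity $\varpi$ such that $|V_s-V_{s'}|\le\varpi(|s-s'|)$ on the common domain. By periodicity,
$$V_{s+k'\cdot\nu}(Z+k)=V_s(Z),\qquad k=(k',k_0)\in\mathbb Z^d\times\mathbb Z.$$

The group $\{k'\cdot\nu:k'\in\mathbb Z^d\}$ is dense in $\mathbb R$. Given $\eta>0$, finitely many of its elements form an $\eta$-dense subset of $[-\sqrt d,\sqrt d]$. Consequently there is $\ell_\eta$ such that each point of the plane $\{X\cdot\nu=0\}$ lies within distance $\ell_\eta$ of some $k\in\mathbb Z^{d+1}$ with $|k'\cdot\nu|<\eta$.

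Let $Z,Z'$ lie on the level $\{X\cdot\nu=s+L\}$, with $L$ large. Choose such a $k$ within distance $\ell_\eta$ of $Z'-Z$. Interior Hölder continuity gives
$$|V_s(Z)-V_s(Z')|\le\varpi(\eta)+|V_s(Z+k)-V_s(Z')|\le\varpi(\eta)+C(\ell_\eta/L)^{\beta_1}\|\phi\|_\infty.$$
By the maximum principle, the same bound holds for the oscillation of $V_s$ on $\{X\cdot\nu\ge s+L\}$.

Hence $V_s$ has a limit $c(s)$ as $X\cdot\nu\to\infty$, at a rate independent of $s$. The function $c$ is continuous and invariant under a dense group of translations, so it is constant. This constant is a positive linear functional of $\phi$, and it equals $1$ when $\phi=1$. ∎

*Proof of Theorem 1.5.* Assume $|g|\le1$ and fix $\eta>0$. The function $\bar g$ is measurable, since it is a pointwise limit of values of half-space solutions. By the theorems of Lusin and Egorov, there are a compact set $E\subset\Sigma$ with $\bar\omega^P(E)>1-\eta$, and a number $L\ge1$, such that:

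- $\bar g|_E$ is continuous;
- the condition that defines $\nu(z)$ holds uniformly for $z\in E$;
- for $z\in E$, the solutions of Lemma 5.1 with $\nu=\nu(z)$ and $\phi=g(z,\cdot)$ are within $\eta$ of $\bar g(z)$ at all heights at least $L/2$.

Extend $\bar g|_E$ to a function $\tilde g\in C_c(\Sigma)$ with $|\tilde g|\le1$.

Run the diffusion of $\mathcal H_\varepsilon$ from $P$, where $L\varepsilon<\delta(P)$. Let $W$ be its first position with $\delta=L\varepsilon$. Choose $R$, independent of $\varepsilon$, so large that $C(R^{-\gamma}+(L/R)^\alpha)\le\eta$. By Theorem 1.2, rescaled, and by (2.2), the event
$$Z_\zeta\in E^{R\varepsilon},\qquad\|Z_\zeta-W\|<R\varepsilon\tag{5.1}$$
has probability at least $1-2\eta$. On this event some $z\in E$ lies within $R\varepsilon$ of $Z_\zeta$, and hence within $2R\varepsilon$ of $W$.

Put $y(Z)=(X-X_z)\cdot\nu(z)$. There are numbers $\eta_\varepsilon\to0$, independent of $z\in E$, such that in $B(z,4R\varepsilon)$ we have
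$$\{y>\varepsilon\eta_\varepsilon\}\subset\Omega\subset\{y>-\varepsilon\eta_\varepsilon\}.$$
In particular $y(W)\ge L\varepsilon/2$ for small $\varepsilon$.

Let $V$ be the bounded $\mathcal H_\varepsilon$-solution in $\{y>-\varepsilon\eta_\varepsilon\}$ with data $g(z,Z^\varepsilon)$. Then $|V(W)-\bar g(z)|\le\eta$. On $\Delta(z,3R\varepsilon)$ we have $|V-u_\varepsilon|=o(1)$ as $\varepsilon\to0$, uniformly in $z\in E$, by (2.2) and the uniform continuity of $g$. The process started at $W$ leaves $B(z,3R\varepsilon)$ by time $\zeta$ with probability at most $\eta$. Hence $|u_\varepsilon(W)-V(W)|\le2\eta+o(1)$.

It follows that $|u_\varepsilon(W)-\tilde g(Z_\zeta)|\le3\eta+o(1)$ on the event (5.1). Let $\omega_\varepsilon^P$ be the parabolic measure of $\mathcal H_\varepsilon$. Since $u_\varepsilon(P)=\mathbb E\,u_\varepsilon(W)$, we obtain
$$\Big|u_\varepsilon(P)-\int\tilde g\,d\omega_\varepsilon^P\Big|\le7\eta+o(1).$$
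By Theorem 1.2, $\omega_\varepsilon^P\to\bar\omega^P$ weakly. Finally $\int|\tilde g-\bar g|\,d\bar\omega^P\le2\eta$, and $\eta$ is arbitrary. ∎

## 6. Proof of the perturbation theorem

Now $A_0,A_1$ are arbitrary matrices satisfying (1.1), $D=A_1-A_0$, and $\Omega$ is thick. We use the relative entropy of probability measures on $\Sigma$ in its Donsker–Varadhan form [DE]:
$$H(\nu\,|\,\nu')=\sup_{f\in C_c(\Sigma)}\Big\{\int f\,d\nu-\log\int e^f\,d\nu'\Big\}.$$
The supremum is unchanged if $f$ ranges over bounded Borel functions. Taking multiples of $\mathbf 1_F$ gives
$$\nu(F)\log\frac1{\nu'(F)}\le H(\nu\,|\,\nu')+\log2.\tag{6.1}$$

Fix a cover of $\Omega$ by balls $B_i=B(W_i,r_i)$, with $r_i=\delta(W_i)/100$, such that the balls $4B_i$ have bounded overlap.

### 6.1. The entropy inequality

**Proposition 6.1.** *Let $m$ be a bounded probability density with compact support in $\Omega$, and let $G$ be its Green potential for $\mathcal H_0$. Then*
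$$H(\omega_0^m\,|\,\omega_1^m)\le\frac1{4\mu}\iint_{\{G>0\}}|D|^2\,\frac{|\nabla G|^2}{G}.$$

*Proof.* Let $f\in C_c(\Sigma)$, and define
$$u(Z)=\int e^f\,d\omega_1^Z,\qquad w=\log u,\qquad w_0(Z)=\int f\,d\omega_0^Z,\qquad \xi=w-w_0.$$
The functions $w$ and $w_0$ are continuous on $\overline\Omega$, and $\xi=0$ on $\Sigma$. They tend to zero at infinity, by the Gaussian bounds. Since $\mathcal H_1w=A_1\nabla w\cdot\nabla w$, we have
$$\mathcal H_0\xi=A_1\nabla w\cdot\nabla w+\operatorname{div}(D\nabla w).$$

Let $\eta\in C_0^\infty(\Omega)$ be nonnegative. Test this equation with $G\eta$, test the equation for $G$ with $\xi\eta$, and subtract. Both $G$ and $\xi$ are locally bounded, so this is justified by mollification in time. We obtain
$$\iint\xi\eta m=\iint\eta\big(G\,A_1\nabla w\cdot\nabla w-D\nabla w\cdot\nabla G\big)+\mathcal R(\eta),\tag{6.2}$$
where
$$\mathcal R(\eta)=\iint\xi\big(G\,\partial_t\eta+A_0^{\mathsf T}\nabla G\cdot\nabla\eta\big)-\iint G\,(A_0\nabla\xi+D\nabla w)\cdot\nabla\eta.$$
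By ellipticity and Young's inequality, the expression in parentheses in (6.2) is at least $-|D|^2|\nabla G|^2/(4\mu G)$ on $\{G>0\}$. It vanishes almost everywhere on $\{G=0\}$.

Assume $0\in\Sigma$. Let $\eta_k$ be the product of two cutoffs with values in $[0,1]$ and the natural derivative bounds. The first equals $0$ on $\{\delta<1/k\}$ and $1$ on $\{\delta>2/k\}$. The second equals $1$ on $B(0,k)$ and $0$ outside $B(0,2k)$.

Let $I_k$ be the set of indices $i$ for which $\eta_k$ is not constant on $B_i$. For large $k$ and $i\in I_k$, the ball $4B_i$ misses $\operatorname{supp}m$. Moreover,
$$\epsilon_k:=\sup_{i\in I_k}\Big(\sup_{B_i}|\xi|+\operatorname*{osc}_{2B_i}w+\operatorname*{osc}_{2B_i}w_0\Big)\longrightarrow0.$$
For such $i$, local boundedness and Caccioppoli's inequality give
$$\sup_{B_i}G\le\frac C{r_i^{d+2}}\iint_{4B_i}G,\qquad \iint_{B_i}|\nabla G|\le\frac C{r_i}\iint_{4B_i}G,$$
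$$\iint_{B_i}\big(|\nabla w|+|\nabla w_0|\big)\le C_f\,\epsilon_k\,r_i^{d+1}.$$
Hence
$$|\mathcal R(\eta_k)|\le C_f\,\epsilon_k\sum_{i\in I_k}\Big(\frac{\sup_{B_i}|\nabla\eta_k|}{r_i}+\sup_{B_i}|\partial_t\eta_k|\Big)\iint_{4B_i}G.$$

By (2.4), $\iint_{\Omega_j}G\le C4^j$. So the first cutoff contributes at most $C$ to this sum. The second contributes at most $C\sum_{2^j\le Ck}(2^j/k+4^j/k^2)\le C$. Thus $\mathcal R(\eta_k)\to0$.

Let $\mathcal E$ denote the right-hand side in the proposition. From (6.2) we get $\iint w_0m\le\iint wm+\mathcal E$. By Jensen's inequality, $\iint wm\le\log\iint um$. Therefore
$$\int f\,d\omega_0^m-\log\int e^f\,d\omega_1^m\le\mathcal E.$$
It remains to take the supremum over $f$. ∎

Put $\tilde a(Z)=\operatorname{ess\,sup}_{B(Z,\delta(Z)/10)}|D|$. We have $\tilde a(Z)\le a(W)$ for all $W\in B(Z,\delta(Z)/10)$. Consequently,
$$\tilde a(Z)^2\le C\iint_{B(Z,\delta(Z)/10)}\frac{a^2}{\delta^{d+2}}.\tag{6.3}$$

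**Corollary 6.2.** *With the notation of Lemma 2.2,*
$$H(\omega_0^m\,|\,\omega_1^m)\le C_m+C\int\sum_{j\le-2}(\tilde a^2)_j^*\,d\omega_0^m.$$
*Here $C_m$ depends only on the structural constants, on $\|m\|_\infty$, and on $\operatorname{diam}(\operatorname{supp}m)+\sup_{\operatorname{supp}m}\delta$.*

*Proof.* The function $G$ is a nonnegative supersolution of the adjoint equation. Test that equation with $\phi^2(G+\epsilon)^{-1/2}$, where $\phi$ is a cutoff between $B_i$ and $2B_i$, and let $\epsilon\to0$. This gives
$$\iint_{B_i\cap\{G>0\}}G^{-3/2}|\nabla G|^2\le Cr_i^{-2}\iint_{2B_i}G^{1/2}.$$
Together with local boundedness, this yields
$$\iint_{B_i\cap\{G>0\}}\frac{|\nabla G|^2}G\le Cr_i^d\sup_{2B_i}G\le\frac C{r_i^2}\iint_{4B_i}G+Cr_i^{d+2}\|m\|_{L^\infty(4B_i)}.$$

For $Z\in4B_i$, we have $|D|\le\tilde a(Z)$ almost everywhere on $B_i$. Summing over $i$, Proposition 6.1 therefore gives
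$$H(\omega_0^m\,|\,\omega_1^m)\le C_m+C\iint G\,\tilde a^2\delta^{-2}.$$
Apply (2.3) on the layers $\Omega_j$ with $j\le-2$. On the remaining layers use (2.4) and $\tilde a\le2\Lambda$. ∎

### 6.2. Proof of Theorem 1.6(i)

By (2.2), fix $L\ge1$ such that, for every operator satisfying (1.1), the parabolic measure with pole $Z$ of $\Sigma\setminus B(Z,L\delta(Z))$ is at most $1/4$. Put $\kappa=3(K+L)$.

By symmetry and inner regularity, it suffices to prove the following. If $E$ is compact, $\mathcal A_\kappa$ is bounded on $E$, and $\omega_0^P(E)>0$, then $\omega_1^P(E)>0$.

Let $U$ be the open set of points that can be reached from $P$ by a path in $\Omega$ along which time strictly decreases. By continuity, there is a small ball, with closure in $U$, on which $\omega_0^Z(E)>0$. Let $m$ be its normalized indicator function. Set
$$\Omega_E=\{Z\in\Omega:\operatorname{dist}(Z,E)<L\delta(Z)\}.$$
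Let $A'=A_1$ in $\Omega_E$ and $A'=A_0$ elsewhere. Denote the corresponding parabolic measure by $\omega'$, and let $\tilde a'\le\tilde a$ be the discrepancy of the pair $A_0,A'$.

Fix $z\in\Sigma$, and let $e$ be a point of $E$ nearest to $z$. Suppose that $Z\in\mathcal C_K(z)$ and $\tilde a'(Z)\ne0$. Then $\operatorname{dist}(Z,E)\le2L\delta(Z)$, and so $\|Z-e\|<2(K+L)\delta(Z)$. Hence $B(Z,\delta(Z)/10)\subset\mathcal C_\kappa(e)$, and (6.3) gives
$$\sum_{j\le-2}\big((\tilde a')^2\big)_j^*(z)\le C\sup_E\mathcal A_\kappa^2.$$
By Corollary 6.2, $H(\omega_0^m\,|\,\omega'^{\,m})<\infty$. By (6.1), $\omega'^{\,m}(E)>0$.

Put $u'(Z)=\omega'^{\,Z}(E)$. Along the $A'$-diffusion, $u'(Z_s)\to\mathbf 1_E(Z_\zeta)$ almost surely as $s\uparrow\zeta$, by Lévy's zero-one law. Hence there is $W\in U$ with $u'(W)>1/2$.

On $\Omega\setminus\Omega_E$ we have $u'\le1/4$. So, with probability greater than $1/4$, the $A'$-diffusion started at $W$ leaves $\Omega_E$ at a point of $E$. This probability depends only on the coefficients in $\Omega_E$. Therefore $\omega_1^W(E)>1/4$. Harnack's inequality, along a path from $P$ to $W$, gives $\omega_1^P(E)>0$. ∎

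### 6.3. Proof of Theorem 1.6(ii)

We verify the hypothesis of Lemma 2.4 for $\mathcal H_1$ at a point $P=(X,t)$. By scaling, assume $\delta(P)=1$. Let $m$ be the normalized indicator function of $B((X,t-\frac14),\frac18)$. By Harnack's inequality, $\omega_1^m\le C\omega_1^P$.

Write $\mathcal A=\mathcal A_{2K}$. By (6.3), $\sum_{j\le-2}(\tilde a^2)_j^*\le C\mathcal A^2$. If $\phi\ge0$ is supported in $\Delta(z,1)$, then Fubini's theorem, (1.4) and Carleson's embedding theorem give
$$\int\mathcal A^2\phi\,d\sigma\le C\int_{\Delta(z,C)}\mathcal M\phi\,d\sigma\le C\|\phi\|_{p'}.$$
By duality and a covering, $\int_{\Delta(z,r)}\mathcal A^{2p}\,d\sigma\le Cr^{d+1}$ for all $z\in\Sigma$ and $r\ge1$.

Let $Z\in\operatorname{supp}m$. For $j\ge0$, let $f_j$ be the restriction of $\mathcal A^2$ to $\{2^j\delta(Z)\le\|z-Z\|<2^{j+1}\delta(Z)\}$. Apply Lemma 2.3 to truncations of $f_j$, and then use Hölder's inequality and $(D_p)$ for $\mathcal H_0$. This gives
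$$\int f_j\,d\omega_0^Z\le C2^{-j\alpha}2^{-j(d+1)/p}\|f_j\|_p\le C2^{-j\alpha}.$$
Summing over $j$ and applying Corollary 6.2, we obtain $H(\omega_0^m\,|\,\omega_1^m)\le C$, uniformly in $P$.

By (2.2), choose $K_1\ge2$ with $\omega_0^m(\Delta(P,K_1))\ge3/4$. By (2.5) and $(D_p)$, we have $\omega_0^m(F)\le C\sigma(F)^{1/p}$ for every Borel set $F$. So there is $\epsilon_0>0$ such that
$$\sigma(E\cap B(P,K_1))\le\epsilon_0\ \Longrightarrow\ \omega_0^m(\Sigma\setminus E)\ge1/2.$$
For such $E$, (6.1) gives $\omega_1^m(\Sigma\setminus E)\ge c$, and hence $\omega_1^P(E)\le1-c_0$. Lemma 2.4 completes the proof. ∎

## 7. Further results and remarks

### 7.1. Graph domains

In a half-space, the height function solves the adjoint effective equation. By boundary comparison, $(D_p)$ then holds for $\bar{\mathcal H}$ for every $p>1$. So Theorem 1.3(ii) contains the large-scale reduction of [N2], in its formulation for the Dirichlet problem.

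Next let $\Omega$ be the cylinder above an arbitrary Lipschitz graph. After flattening, the coefficients of $\bar{\mathcal H}$ are independent of the transverse variable. By [AEN, Theorem 1.5], $\bar{\mathcal H}$ satisfies $(D_p)$ for some $p$. If $A$ is also periodic in time, a linear change of variables turns $\bar{\mathcal H}$ into the heat operator, and $p=2$ is allowed by [FS].

The local estimates [N2, Theorem 1.7 and Lemma 7.1] use no periodicity. Therefore, when the coefficients are periodic in the original variables, the compatibility condition between the graph and the lattice in [N2, Corollary 7.7] can be dropped. This applies to the nonsymmetric statement there, and to the $L^2$ estimate if the coefficients are also periodic in time.

For space-time periodic $A$, Corollary 1.4 and [LM] give uniform estimates, for some $p$, above every regular Lip(1,1/2) graph. Conversely, suppose that $\Sigma$ is time-symmetrically Ahlfors regular and that $\Omega$ has interior corkscrews. By Corollary 1.4 and [BHMN, Theorem 1.1], such uniform estimates force $\Sigma$ to be parabolic uniformly rectifiable.

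### 7.2. Elliptic operators

If $A$ and $\Omega$ do not depend on time, the spatial marginal of parabolic measure is elliptic measure. Theorems 1.2, 1.5 and 1.6(i) therefore contain the corresponding elliptic statements.

### 7.3. Scope of the results

In Theorems 1.2 and 1.3, periodicity enters only through Lemma 3.1. Both theorems hold for any pair of operators that satisfies the conclusion of that lemma.

The arguments use the maximum principle and do not apply to systems. We have not tried to optimize $\gamma$, and Theorem 1.5 gives no rate. In Theorem 1.3(ii), local solvability remains a hypothesis, as it must for measurable coefficients. We do not address the Neumann and regularity problems.
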